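\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem*{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\ssum}{\sideset{}{^*}\sum}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\md}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\tP}{\widetilde\Pi}
\begin{document}
\title{The sixth moment of Dirichlet $L$-functions beyond the large sieve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate, unconditionally and with a power saving, the sixth power mean of
Dirichlet $L$-functions over the primitive characters of conductor at most $Q$
and over $t\in[T,2T]$, for $T^{2/3+\varepsilon}\le Q\le T$. The large sieve
controls this mean only when $Q$ is about as large as $T$.
\end{abstract}
\maketitle

\section{Introduction}

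For the Dirichlet $L$-functions to a single modulus $q$, the highest even moment
that can be evaluated is the fourth. Its leading term at the central point was
found by Heath-Brown \cite{HB1} and Soundararajan \cite{S}, and Young \cite{Y}
saved a power of $q$ for prime moduli. Bui and Heath-Brown \cite{BH} included an
integral over $t\in[0,T]$, uniformly in $q$ and $T$, and Wu \cite{W} obtained a
power saving there too. In these problems the Dirichlet polynomials are no longer
than the family is large.

To keep this feature for the sixth moment one must average over $q$ as well. Put
\[
\mathcal M(Q,T)=\sum_{q\le Q}\ \ssum_{\chi\md q}\int_{-T}^{T}|L(\tfrac12+it,\chi)|^6dt,
\]
the asterisk restricting the sum to primitive characters. The large sieve (see
Gallagher \cite{G} and Huxley \cite{Hu}) gives
\begin{equation}\label{ls}
\mathcal M(Q,T)\ll(QT)^\varepsilon\big(Q^2T+(QT)^{3/2}\big),
\end{equation}
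which is essentially sharp for $Q\ge T$. Conrey, Iwaniec and Soundararajan
\cite{CIS} proved an asymptotic formula with $t$ essentially bounded, and
Chandee, Li, Matom\"aki and Radziwi\l\l\ \cite{CLMR} removed the integral. Their
method exchanges a congruence $n_1\equiv n_2\md q$ for one to the complementary
modulus $|n_1-n_2|/q$. At height $T$ the new modulus has size $(QT)^{1/2}$, so
nothing is gained once $T\ge Q$.

We shall pass this barrier, and verify the conjecture of Conrey, Farmer, Keating,
Rubinstein and Snaith \cite{CFKRS} for $T$ almost as large as $Q^{3/2}$. For
triples $\alpha,\beta$ of small complex numbers write
\[
L_\alpha(s,\chi)=\prod_{i=1}^3L(s+\alpha_i,\chi)=\sum_n\frac{\sigma_\alpha(n)\chi(n)}{n^s},
\qquad
\mathcal Z_q(\alpha,\beta)=\sum_{(n,q)=1}\frac{\sigma_\alpha(n)\sigma_\beta(n)}{n},
\]
the last series being continued analytically. Let
\begin{equation}\label{recipe}
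P_q(x;\alpha,\beta)=\sum_{\substack{I,J\subseteq\{1,2,3\}\\|I|=|J|}}
\exp\Big(-x\sum_{i\in I}\alpha_i-x\sum_{j\in J}\beta_j\Big)\mathcal Z_q(\alpha',\beta'),
\end{equation}
where $\alpha'$ arises from $\alpha$ on replacing $(\alpha_i)_{i\in I}$ by
$(-\beta_j)_{j\in J}$, and $\beta'$ from $\beta$ on replacing $(\beta_j)_{j\in J}$
by $(-\alpha_i)_{i\in I}$. By \cite{CFKRS} this is holomorphic at
$\alpha=\beta=0$, where it is a polynomial $P_q(x)$ of degree $9$ with leading
coefficient
\[
\frac{42}{9!}\prod_p\Big(1-\frac1p\Big)^4\Big(1+\frac4p+\frac1{p^2}\Big)
\prod_{p|q}\frac{(1-1/p)^5}{1+4/p+1/p^2}.
\]

\begin{theo}
For every $\varepsilon>0$ there is a $\delta>0$ such that, for
$T^{2/3+\varepsilon}\le Q\le T$,
\[
\sum_{q\le Q}\ \ssum_{\chi\md q}\int_T^{2T}|L(\tfrac12+it,\chi)|^6dt
=\sum_{q\le Q}\varphi^*(q)\int_T^{2T}P_q\Big(\log\frac{qt}{2\pi}\Big)dt+O(Q^2T^{1-\delta}),
\]
where $\varphi^*(q)$ counts the primitive characters modulo $q$.
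\end{theo}

On the way we sharpen \eqref{ls}.

\begin{theo}
For $Q,T\ge1$ we have $\mathcal M(Q,T)\ll(QT)^\varepsilon(Q^2T+QT^{5/3})$.
\end{theo}

The off-diagonal terms count solutions of $n_1-n_2=qr$, weighted by
$d_3(n_1)d_3(n_2)$. We detect this equation by the $\delta$-method with shortened
moduli, a device of Munshi \cite{Mu}. After Voronoi summation the sum over $q$ and
$r$ becomes a combination of translations of a function on $\Z^2$, and this
function is almost invariant under $SL_2(\Z)$. We may therefore average over the
direction of translation. The averaged operator is dominated by a positive one,
and that leads back to a moment with much smaller conductors. In automorphic
terms the positivity is that of the sixth moment for $\Gamma_1(k)$, with
$k\le T^{2/3}$, and our exponential sums are those met by Iwaniec and Li \cite{IL}
and by Chandee and Li \cite{CL} for that family. No spectral theory is used,
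however. The main term is computed along the lines of Conrey and Gonek \cite{CG}
and Hughes and Young \cite{HY}.

\begin{rem}
A proof of the Riemann Hypothesis for Dirichlet $L$-functions has recently been
announced; see \cite{Liu}. We do not use it. It would imply Theorem 2, but no way
is known to derive an asymptotic formula such as Theorem 1 from it.
\end{rem}

\begin{rem}
We remain far from the conjecture for a single modulus. The exponent $2/3$ comes
from a diagonal term, and is the limit of the argument. For small $Q$ Theorem 2 is
weaker than known bounds; for $Q=1$ see de Faveri and Pandey \cite{FP}.
\end{rem}

\section{Auxiliary lemmas}

Throughout, $T$ is large, all parameters lie between fixed powers of $T$, and
$D\ge1$ is at most a sufficiently small power of $T$. We write $A\prec B$ for
$A\ll T^\varepsilon D^{O(1)}B$, and $A\approx B$ for $A\prec B\prec A$. Terms
smaller than every power of $T$ are \emph{negligible}, and are omitted. A smooth
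function is \emph{inert} if its derivatives of order $j$ are
$O_j((T^\varepsilon D^{O(1)})^{j+1})$ and it has a fixed compact support, on which
its variables are of order $1$ unless we say otherwise. The variables of an inert
function can be separated by Fourier or Mellin inversion at a cost $\prec1$. The
letter $W$ denotes an inert function, not always the same. Every triple of shifts
has sum zero and entries $O(1/\log T)$.

Put $A(m,n)=\sum_{d|(m,n)}\mu(d)\sigma_{-\alpha}(m/d)\sigma_\alpha(n/d)$. For
$v=(c,b)\in\Z^2$ with $c\ge1$ let $m=\gcd(c,b)$, and let $x(v)=a/(c/m)$, where $a$
is inverse to $b/m$ modulo $c/m$. Writing $\nu=m^2n$, we define
\begin{align*}
\mathcal L(s;v)&=\sum_nA(m,n)\,m\,\nu^{-s}e(nx(v)),\\
\Pi_X(t;v)&=\sum_nA(m,n)\,m\,\nu^{-1/2-it}W(\nu/X)e(nx(v)).
\end{align*}
An asterisk on $\mathcal L$ or $\Pi$ means that $\alpha$ is replaced by $-\alpha$,
and
\[
\tP_N(t;c,b)=c^{-1/2}\sum_{d\md c}e(bd/c)\,\Pi_N^*(t;c,d).
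\]

\begin{lemm}
The function $\mathcal L(s;v)$ is meromorphic, of polynomial growth in vertical
strips, with poles at most at the points $1-\alpha_i$. It satisfies
\[
\mathcal L(s;c,b)=c^{1-3s}\sum_\pm\gamma_\pm(s)\sum_{d\md c}e(\pm bd/c)\,\mathcal L^*(1-s;c,d),
\]
where $2\gamma_\pm=\gamma_0\mp i\gamma_1$ and
$\gamma_a(s)=\pi^{3s-3/2}\prod_i\Gamma(\frac{1-s-\alpha_i+a}2)/\Gamma(\frac{s+\alpha_i+a}2)$.
\end{lemm}
\begin{proof}
This is the Voronoi formula for $GL(3)$; the usual Kloosterman sums appear on
grouping the $d$ according to $\gcd(c,d)$. It is due to Miller and Schmid
\cite{MS} for cusp forms and to Li \cite{Li} for $\alpha=0$. The proof of K\i ral
and Zhou \cite{KZ} deduces it from the Hecke relations and the functional
equations of the twists, and applies to every $\alpha$.
\end{proof}

\begin{lemm}
Let $c\asymp C'$ and $\pm t\asymp J$, with $J$ at least a fixed power of $T$. Then
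$\Pi_X(t;c,b)$ is a sum, over dyadic $N\approx(C'J)^3/X$, of integrals
\[
\int_{|\tau|\prec1}\rho(\tau)\gamma_\pm(\tfrac12+it+i\tau)c^{-3i(t+\tau)}
\tP_N(-t-\tau;c,\pm b)\,d\tau,\qquad\rho(\tau)\prec1.
\]
The same holds with $\Pi$ and $\tP$ interchanged, on changing the signs of $b$ and
$\alpha$ in the appropriate places.
\end{lemm}
\begin{proof}
Apply Mellin inversion and Lemma 1, and partition the dual series smoothly. By
Stirling's formula $\gamma_\mp$ is negligible. Other sizes of $N$ are negligible
too, as we see by moving the line of integration far to the left or right. The
poles are at distance $\gg J$ from the effective range of integration. The last
assertion follows by Fourier inversion modulo $c$.
\end{proof}

\begin{lemm}
{\rm(i)} If $\phi(x)$ is $x$, $\sqrt x$ or $\log x$, and $J\ge1$, then
\[
\sum_{c\le C'}\ \ssum_{a\md c}\int_{-J}^J\Big|\sum_{n\asymp N}a_ne\Big(\frac{an}c+\xi\phi\Big(\frac nN\Big)\Big)\Big|^2d\xi
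\ll(C'^2J+N)\sum|a_n|^2.
\]
{\rm(ii)} If $x^j\phi^{(j)}(x)\ll Z^j$ with $Z\ge1$, and $I'$ is the
$ZT^\varepsilon$-neighbourhood of an interval $I$, then
\[
\int_I\Big|\sum_{n\asymp N}a_n\phi(n)n^{it}\Big|^2dt\ll\int_{I'}\Big|\sum_{n\asymp N}a_nn^{it}\Big|^2dt.
\]
\end{lemm}
\begin{proof}
Part (i) is the hybrid large sieve \cite{G}. In (ii) the first sum is a
convolution of the second with a kernel of effective width $ZT^\varepsilon$. We
restrict the second sum to $I'$ and use Plancherel's theorem.
\end{proof}

Lemma 2 and Lemma 3(i) show that, with $X'=(C'J)^3/N$,
\begin{equation}\label{mass}
\sum_{c\asymp C'}\sum_{\substack{b\md c\\\gcd(b,c)=m}}\int_{|t|\asymp J}|\tP_N(t;c,b)|^2dt\prec\frac{C'^2J+X'}{m^2}.
\end{equation}

Theorem 2 will be proved by lowering the exponent $\kappa\in(0,1]$ in the
hypothesis
\[
(\mathrm H_\kappa)\qquad
\mathcal M(Q_1,T_1)\ll\mathcal B(Q_1,T_1):=(Q_1T_1)^\kappa(Q_1^2T_1+Q_1T_1^{5/3})
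\qquad(Q_1,T_1\ge1).
\]
By H\"older's inequality, the functional equation and convexity, this implies the
same bound, apart from a factor $T^\varepsilon$, for the mean of
$|L_\alpha(s,\chi)|^2$ on any line $\Re s=\frac12+O(1/\log T)$. On such a line, if
$e_3|d$, we have
\begin{equation}\label{addmult}
\sum_{p\md d}\Big|\sum_{e_3|n,\ (n,e_1)=1}\frac{\sigma_\alpha(n)e(np/d)}{n^s}\Big|^2
\ll T^\varepsilon\sum_{q|d/e_3}\ \ssum_{\chi\md q}|L_\alpha(s,\chi)|^2 .
\end{equation}
To see this, apply Parseval's identity, sort the $n$ according to $d_1=(n,d)$, and
detect their classes by characters modulo $d/d_1$. Each resulting series is
$d_1^{-s}L_\alpha(s,\chi)$ times a finite Euler product of size
$O(T^\varepsilon)$.

Now let $S(\theta)=\sum_nA(m,n)W(n/X)e(n\theta)$. We write
$S(p/q+\xi)=S^\sharp(p/q,\xi)+S^\flat(p/q,\xi)$, where
$S^\sharp=\int\varrho(x)W(x/X)e(\xi x)dx$ and $\varrho(x)$ is the sum of the
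residues of $x^{s-1}\sum_nA(m,n)e(np/q)n^{-s}$. Thus $S^\sharp$ is negligible
unless $\xi\prec1/X$, and $S^\sharp\prec X/q$ if $m=(p,q)=1$.

\begin{lemm}
For $Q_1,T_1\ge1$ the quantity
$\sum_{q\le Q_1}\sum_{p\md q}\int_{|\xi|\le T_1/X}|S^\flat(p/q,\xi)|^2d\xi$ is
\[
\prec\mathcal A(Q_1,T_1,X):=Q_1^2T_1+\min\big\{(Q_1T_1)^3/X,\ Q_1T_1X^{1/3}\big\}.
\]
Under $(\mathrm H_\kappa)$ it is also $\prec\mathcal B(Q_1,T_1)$.
\end{lemm}
\begin{proof}
Suppose that $m=1$. Then $S^\flat$ is an integral of the Dirichlet series along
$\Re s=\frac12$, $|\Im s|\prec T_1$. By Plancherel's theorem its mean square is
bounded by that of the series, and \eqref{addmult} gives the second claim.

For the first, consider reduced fractions with $q\asymp Q_0$, each of which occurs
$O(Q_1/Q_0)$ times. We may apply Lemma 3(i) to $S$ itself, the polar terms
contributing $\prec X$. Alternatively we may use Lemma 1, truncate the dual series
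at $\nu\prec(Q_0T_1)^3/X$, and then apply Plancherel's theorem, Parseval's identity
modulo $q$ and Lemma 3(i). This gives $Q_0^2T_1+\min\{X,(Q_0T_1)^3/X\}$, which
suffices.

For general $m$ we insert the definition of $A(m,n)$. The term belonging to $d|m$
is bounded by $\sum_{d_1|d}d_1/d$ times the case $m=1$ with parameters
$Q_1/d_1$, $T_1$, $X/d$.
\end{proof}

The next lemma carries information back from the dual side.

\begin{lemm}
Let $J$ be as in Lemma 2. Put $X'=(C'J)^3/N$ and $T_1=X'S_1/(Q_1C')$, and suppose
that $T_1/J$ exceeds a sufficiently large quantity $T^\varepsilon D^{O(1)}$. Let
$n(c,b)$ be the number of solutions of $q\equiv bs\md c$ with $|q|\asymp Q_1$,
$|s|\asymp S_1$. Then
\[
\sum_{c\asymp C'}\sum_{\substack{b\md c\\\gcd(b,c)=m}}n(c,b)\int_{|t|\asymp J}|\tP_N(t;c,b)|^2dt
\prec\Big(1+\frac{C'^2J}{X'}\Big)\mathcal A\Big(\frac{Q_1}m,T_1,\frac{X'}{m^2}\Big).
\]
Under $(\mathrm H_\kappa)$ we may replace $\mathcal A$ by $\mathcal B(Q_1/m,T_1)$.
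\end{lemm}
\begin{proof}
Lemma 2 replaces $\tP_N$ by $\Pi_X$ with $X\approx X'$. Write $x(c,b)=a/c'$ and
$X''=X'/m^2$. Expanding $n^{-1/2-it}$, smoothly localised, as a Fourier integral
and using Plancherel's theorem, we bound the integral by
$\int_{|\xi|\prec J/X''}|S(a/c'+\xi)|^2d\xi$, where $S$ has length $\approx X''$.
The congruence gives $q=mq'$ and
\[
\frac a{c'}=\frac p{q'}+\frac s{q'c'},\qquad\Big|\frac s{q'c'}\Big|\asymp\frac{T_1}{X''},
\]
for some $p$. Hence the arc of integration is at distance $\asymp T_1/X''$ from
$p/q'$, where $S^\sharp$ is negligible. For given $p$ and $q'$ the fractions
$a/c'$ are distinct, so that the arcs overlap $\prec1+C'^2J/X'$ times. We now
apply Lemma 4.
\end{proof}

\begin{lemm}
Let $C$ be at least a fixed power of $T$. There are functions $\Delta_c(\xi)$ such
that
\[
\mathbf 1_{l=0}=\sum_{c\le C}\ \ssum_{a\md c}\int_\R\Delta_c(\xi)\,e\big(l(a/c+\xi)\big)d\xi\qquad(l\in\Z),
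\]
with $c^i\xi^j\partial_c^i\partial_\xi^j\Delta_c(\xi)\ll(1+cC|\xi|)^{-k}$ for all
$i,j,k$. Moreover $\Delta_c(\xi)-1$ is negligible if $c\le CT^{-\varepsilon}$ and
$|\xi|\le C^{-2}$.
\end{lemm}
\begin{proof}
Take the $\delta$-symbol of Duke, Friedlander and Iwaniec \cite{DFI} in the form
\cite[Theorem 1]{HB2}, multiply it by a smooth cut-off to $|l|\le C^2/2$, and take
the Fourier transform in $l$. The estimates follow from
\cite[Lemmas 5 and 9]{HB2}.
\end{proof}

We come to the principal lemma. Let $\Gamma=SL_2(\Z)$ and $G=SL_2(\R)$. Given
$v=mv'$ with $v'$ primitive and $m\ge1$, choose $v''$ so that the matrix with rows
$v'',v'$ lies in $\Gamma$. For $g\in GL_2^+(\R)$ put $x(v,g)=(v''g)_2/(v'g)_2$
modulo $1$. Then $x(v\gamma,g)=x(v,\gamma g)$ for $\gamma\in\Gamma$, and
\begin{equation}\label{base}
x(v,g)=x(v)-\frac{m^2g_{22}}{c\,(vg)_2}\qquad(v=(c,d),\ c>0).
\end{equation}
Define $\Pi_N^*(t;v,g)$ by using $x(v,g)$ in place of $x(v)$. With $\psi$ inert on
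$\{y_1\ll1,\ y_2\asymp1\}$, put
\[
F(v,g)=\psi(vg/V)\,\Pi_N^*(t;v,g),\qquad\widehat F(\theta,g)=\sum_{v\in\Z^2}F(v,g)e(-v\theta),
\]
where $\theta\in\R^2/\Z^2$ is a column vector.

\begin{lemm}
Suppose that $K\ge1$, $NKU\le V^3$ and $KU\le V\le KUJT^{-1/50}$. Put $C_1=UV$ and
$\Lambda=J+C_1J^3/N$, and let $n(\theta,g)$ count the $(k,z)\in\Z\times\Z^2$ with
$|k|\asymp K$ and $|g^{-1}(k\theta-z)|\le1/U$. Then
\begin{align*}
\mathcal N:={}&U^2\int_{|t|\asymp J}\int_{\Gamma\backslash G}\int_{\R^2/\Z^2}
|\widehat F(\theta,g)|^2n(\theta,g)\,d\theta\,dg\,dt\\
\prec{}&V^2(JK+\sqrt N)+NU^2+C_1\Big(\frac NJ+J\sqrt N+C_1\Lambda\Big)
+KC_1\Lambda\big(\Lambda+\sqrt{C_1}+N^{1/3}\big).
\end{align*}
\end{lemm}
\begin{proof}
Choose a radial function $\upsilon$ whose Fourier transform is a smooth compactly
supported majorant of the unit disc. Poisson summation gives
\[
U^2n(\theta,g)\le\sum_kW(|k|/K)\sum_{u\in\Z^2}\upsilon(ug/U)e(ku\theta).
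\]
On unfolding $v$ to $(0,m)$ we find that
$\int_{\Gamma\backslash G}\sum_v|F(v,g)|^2dg\prec\sum_mV^2/m^2$. Thus $u=0$
contributes $\prec JKV^2$.

We unfold the other vectors to the multiples of $(0,1)$. From now on $u\in\R^2$
denotes the second row of $g$. The first row is $u^*+xu$, with $u^*\perp u$,
$|u^*|=1/|u|$ and $0\le x<1$. We are left with
\begin{equation}\label{unf}
\int_{|t|\asymp J}\int_{|u|\prec U}\int_0^1\sum_c\int_0^1|\Xi(\vartheta)|\,
\Big|\sum_dF((c,d),g)e(-d\vartheta)\Big|^2d\vartheta\,dx\,du\,dt,
\end{equation}
where $\Xi(\vartheta)=\sum_kW(|k|/K)\sum_{\ell\ne0}\upsilon(\ell u/U)e(k\ell\vartheta)$.
Poisson summation in $k$ and in $\ell$ gives, respectively,
\begin{align}
\Xi(\vartheta)&\prec K\,\#\{0<\ell\prec U/|u|:\ \|\ell\vartheta\|\prec1/K\},\label{X1}\\
\Xi(\vartheta)&\prec K+\frac U{|u|}\,\#\{k\asymp K:\ \|k\vartheta\|\ll|u|/U\}.\label{X2}
\end{align}
Put $Y=V/|u|$. If $c=0$ then $|d|\asymp Y$ and $Y\ll\sqrt N$, and the integral
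over $x$ is $\prec Y^2$. By \eqref{X1} these terms contribute $\prec JC_1\sqrt N$.

By symmetry we may now take $c>0$. We have $(c,d)g=y=cu^*+su$ with $s=cx+d$, so
that $c\ll V|u|$ and $s\ll Y$. We use \eqref{base}, apply Poisson summation in $d$
modulo $c$, and integrate over $x$. Then \eqref{unf} becomes
\[
\int\sum_c\frac1c\sum_{b\md c}\int_\R|\Xi(\eta-b/c)|\int_{|t|\asymp J}|\tP_N[I_\eta](t;c,b)|^2dt\,d\eta\,du.
\]
Here the bracket means that the terms of $\tP_N$ carry the extra factor
\[
I_\eta(\nu)=\int\psi(y/V)\,e\Big(-\frac{\nu u_2}{cy_2}-s\eta\Big)ds.
\]
The first term in the phase has size at most $Z=N/(cY)$. We restrict to
$c\asymp C'$, put $X'=(C'J)^3/N$, and fix a sufficiently large $\Omega\prec1$.

\emph{Case 1: $Z\le J/\Omega$.} Here $\eta\prec(1+Z)/Y$. We bound $\Xi$ on this
range by \eqref{X1}, and restrict to $\ell\asymp L$. Then $|u|\prec U/L$,
$C'\prec C_1/L$, and $\ell b\equiv q\md c$ for some
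\begin{equation}\label{qsize}
q\prec\frac{C'}K+\frac{LN}{Y^2}\asymp\frac{C'}K+\frac{LC'^2Z^2}N.
\end{equation}
Since $NKU\le V^3$, this implies $q\prec C_1/K$. We apply Plancherel's theorem in
$\eta$, remove the factor $e(-\nu u_2/cy_2)$ by Lemma 3(ii), and note that
$\int Y\,du\prec C_1/L$. The contribution is
\begin{equation}\label{case1}
\prec\frac{KC_1}{LC'}\sum_{c\asymp C'}\sum_{b\md c}\sum_{\ell\asymp L}\int_{|t|\asymp J}|\tP_N(t;c,b)|^2dt,
\end{equation}
where $\ell$ is subject to the congruence. If $C'\le\Omega N/(KJ^2)$ we drop the
congruence, and \eqref{mass} gives $\prec C_1N/J$.

Otherwise \eqref{qsize} shows that $q\prec\Omega^{-1}LC'^2J^2/N$, so that Lemma 5
applies to the terms with $q\ne0$. After summing over $m$, they contribute
\[
\prec KC_1\Big(\frac{X'}{C'^2}+J\Big)\Big(\frac{C_1}K+\min\Big\{\frac{X'L^2}{C'^2},X'^{1/3}\Big\}\Big).
\]
Now $X'/C'^2\prec C_1J^3/(NL)$ and $X'^{1/3}\prec C_1J/(LN^{1/3})$. We pair
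$X'/C'^2$ with the first term of the minimum, and $J$ with the geometric mean of
the two terms. This gives $\prec C_1^2\Lambda+KC_1\Lambda(\Lambda+N^{1/3})$.

If $q=0$ then $c_0=c/\gcd(b,c)$ divides both $c$ and $\ell$, whence
$c_0^2\prec C_1$. There are $O(C'L/c_0)$ triples $(c,b,\ell)$ for each $c_0$. By
Lemma 2 and Lemma 3(i) the integral is $\prec J+X'c_0^2/C'^2\prec\Lambda c_0$.
These terms therefore contribute $\prec KC_1\Lambda\sqrt{C_1}$ to \eqref{case1}.

\emph{Case 2: $Z>J/\Omega$.} The hypotheses give $N/V^2\le V/(KU)=o(Z)$. Hence
$|cu^*|=N/(VZ)=o(V)$, and so $|u_2|\asymp|u|$. By stationary phase, $I_\eta(\nu)$
is negligible unless $\eta\asymp Z/Y$, when it equals
\[
YZ^{-1/2}e\big(\pm\xi_\eta\sqrt{\nu/N}\big)W(\nu/N),\qquad\xi_\eta=2\sqrt{N\eta/c}\asymp Z.
\]
By Lemma 3(ii) we may drop $W$ and replace $\xi_\eta$ by any $\xi$ within $J$ of
it, provided that we integrate over all $|t|\prec J$. We average over these $\xi$.
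For given $\xi$ the variable $\eta$ lies in an interval of length $O(J/Y)$. Let
$\Xi^\circ$ be the largest integral of $|\Xi(\eta-b/c)|$ over such an interval,
with $\eta\asymp Z/Y$. Parseval's identity in $b$, followed by Lemma 3(i) in the
variable $\xi$, bounds the contribution by
\begin{equation}\label{case2}
\int\frac{Y^2}{C'Z}\,\Xi^\circ\,(C'^2Z+N)\,du\prec\int\Big(\frac{NY}J+Y^3\Big)\Xi^\circ\,du.
\end{equation}
From \eqref{X1} we have $\Xi^\circ\prec1+JU/V$, so the first term gives
$\prec NC_1/J+NU^2$.

For the second term we use \eqref{X2}. A fraction $a/k$ that is counted there lies
within $O(V/(KUY))=o(Z/Y)$ of $\eta-b/c$. Thus $0<|a/k+b/c|\ll N/(cY^2)$, and its
reduced denominator is $\gg Y^2/N$. There are $O(1+k_0^2J/Y)$ relevant reduced
fractions with denominator of size $k_0$, each with $O(K/k_0)$ representations.
Hence
\[
\Xi^\circ\prec KJ/Y+\min\{1,N/Y^2\}\le(KJ+\sqrt N)/Y.
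\]
As $1/V\ll|u|\prec U$, the second term of \eqref{case2} is
$\prec V^2(JK+\sqrt N)$.
\end{proof}

\section{The main term}

Let $T^{2/3}\le Q\le T$, and let $D_0$ be a small power of $T$. Let $\Psi$ and $w$
be smooth functions supported in $[\frac12,3]$, with $j$-th derivatives
$O(D_0^j)$. We take $\alpha=(z,2z,-3z)$ and $\beta=10\alpha$, with
$|z|=1/\log T$, and consider
\[
\mathcal I=\sum_q\Psi\Big(\frac qQ\Big)\ssum_{\chi\md q}\int w\Big(\frac tT\Big)
L_\alpha(\tfrac12+it,\chi)L_\beta(\tfrac12-it,\overline\chi)\,dt.
\]
In this section we assume Theorem 2, though \eqref{kernel} and \eqref{pred} do not
depend on it.

Put $\mathcal G(s)=e^{s^2}\prod_{i,j}(1-4s^2/(\alpha_i+\beta_j)^2)$. We use the
approximate functional equation with this weight, and apply Stirling's formula on
the line $\Re s=1/\log T$. The relative error is $O(T^{\varepsilon-1})$. By
Theorem 2 we obtain
$\mathcal I=\mathcal D_{\alpha,\beta}+\mathcal D_{-\beta,-\alpha}+O(Q^2T^\varepsilon)$,
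where
\begin{gather*}
\mathcal D_{\alpha,\beta}=\sum_q\Psi\Big(\frac qQ\Big)\ssum_{\chi\md q}\ \sum_{n_1,n_2}
\sigma_\alpha(n_1)\sigma_\beta(n_2)\chi(n_1)\overline\chi(n_2)\mathcal K(n_1,n_2),\\
\mathcal K(n_1,n_2)=\int w\Big(\frac tT\Big)\Big(\frac{n_2}{n_1}\Big)^{it}\frac1{2\pi i}
\int_{(1)}\frac{\mathcal G(s)(qt/2\pi)^{3s}}{(n_1n_2)^{1/2+s}}\frac{ds}s\,dt.
\end{gather*}
For $(n_1n_2,q)=1$ the sum over $\chi$ is $\sum\mu(e_1)\varphi(d)$, taken over
$q=e_1d$ with $d|n_1-n_2$. We write $\varphi(d)=d\sum_{e_2|d}\mu(e_2)/e_2$ and
remove the condition $(n_1n_2,d)=1$ by M\"obius inversion. Then
\begin{equation}\label{sieve}
\mathcal D_{\alpha,\beta}=\sum_{e_1,e_2,e_3}\frac{\mu(e_1)\mu(e_2)\mu(e_3)}{e_2}
\sum_{[e_2,e_3]|d}d\,\Psi\Big(\frac{e_1d}Q\Big)\sum_{n_1\equiv n_2\md d}a_1(n_1)a_2(n_2)\mathcal K(n_1,n_2),
\end{equation}
where $a_1$ and $a_2$ are $\sigma_\alpha$ and $\sigma_\beta$ restricted to
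$e_3|n$, $(n,e_1)=1$.

Let $\varrho_i(x;c)$ be the sum of the residues of
$x^{s-1}\sum_na_i(n)e(n/c)n^{-s}$. For $l\ne0$, the \emph{expected value} of a sum
$\sum_{n_1-n_2=l}a_1(n_1)a_2(n_2)\mathcal K(n_1,n_2)$ is defined to be
\[
\sum_{c\ge1}\ \ssum_{a\md c}e(-al/c)\int\varrho_1(y+l;c)\varrho_2(y;c)\mathcal K(y+l,y)\,dy.
\]
Let $\mathcal D^\circ$ be the result of replacing the terms of \eqref{sieve} with
$n_1\ne n_2$ by their expected values. Here we may confine ourselves to
$|l|\le T^{10}$.

For $y\in\Z_p$ of valuation $k$ put
$f_{i,p}(y)=\sigma_\alpha(p^k)p^{k\alpha_i}/z_{i,p}$, where $z_{i,p}$ is the Euler
factor of $z_i=\prod_{i'\ne i}\zeta(1+\alpha_{i'}-\alpha_i)$. Define $f'_{j,p}$
and $z_j'$ in the same way from $\beta$. Since only principal characters produce
poles,
\[
\varrho_1(x;c)=\sum_iz_ix^{-\alpha_i}\prod_p\int f_{i,p}(y)\,e(\{y/c\}_p)\,dy,
\]
where the integrals are over the $y\in\Z_p$ satisfying the conditions imposed on
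$n$. In particular $\varrho_1,\varrho_2\ll(cT)^\varepsilon/[c,e_3]$.

We first truncate \eqref{sieve}. Localise $n_1$ smoothly to $n_1\asymp X$, where
$X\ll(QT)^{3/2+\varepsilon}$. Write $n_1-n_2=dr$, $Q'=Q/e_1$ and $R=X/(Q'T)$. The
substitution $t=-2\pi x(n_1-n_2)/(dR\log(n_1/n_2))$ brings $\mathcal K$ to the
form
\begin{equation}\label{kernel}
\frac TX\int\Phi\Big(\frac{n_1}X,\frac{n_2}X,\frac d{Q'},x\Big)e\Big(\frac{xr}R\Big)dx,
\end{equation}
with $\Phi$ inert and $\Phi\ll T^\varepsilon$. Note that $\Phi$ vanishes near
$x=0$. So by Taylor expansion in $dr/X$ and Poisson summation, the sum of the
integral over the non-zero $r$ in any subgroup of $\Z$ is $O(T^\varepsilon)$. We
now write the sum over $a$ as $\sum_{k|(c,l)}k\mu(c/k)$, bounding it by $|l|$ when
$c>T^{20}$. It follows that, for each $d$,
\begin{equation}\label{pred}
\text{the expected value of the terms with $r\ne0$ is }O(T^{1+\varepsilon}/e_3).
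\end{equation}
The diagonal terms obey the same bound. Hence the terms with $\max e_i>D_0$
contribute $O(Q^2T^{1+\varepsilon}/D_0)$ to $\mathcal D^\circ$. In
$\mathcal D_{\alpha,\beta}$ we detect the congruence by additive characters, and
apply \eqref{addmult} and Theorem 2. Each pair $e_1,e_3$ contributes
\[
\ll T^\varepsilon\big\{(Q/e_1e_3)^2T+(Q/e_1e_3)T^{5/3}\big\},
\]
with a further factor $1/D_0$ for the terms $e_2>D_0$.

When $\max e_i\le D_0$, the function $a_1(n)$ is a linear combination of the
$\sigma_\alpha(n/h)$ with $h|(e_1e_3)^3$, and similarly for $a_2$. We take
$D=D_0^6$, and are led to sums
\begin{equation}\label{Sigma}
\Sigma=\sum_{f|d}\ \sum_{r\ne0}\ \sum_{n_1-n_2=dr}\sigma_\alpha\Big(\frac{n_1}h\Big)\sigma_\beta\Big(\frac{n_2}{h'}\Big)
\int\Phi\Big(\frac{n_1}X,\frac{n_2}X,\frac d{Q'},x\Big)e\Big(\frac{xr}R\Big)dx.
\end{equation}
Here $d$ runs over the multiples of a square-free number $f$, and $h,h',f\le D$.
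If $\Sigma^\circ$ is the expected value of $\Sigma$, we have shown that
\begin{equation}\label{reduce}
\mathcal D_{\alpha,\beta}-\mathcal D^\circ\ll T^\varepsilon\Big(\frac{Q^2T}{D_0}+QT^{5/3}
+D_0^{O(1)}\max\frac{QT}X|\Sigma-\Sigma^\circ|\Big).
\end{equation}

We now evaluate the part of $\mathcal D^\circ$ that belongs to a given $q$. In the
diagonal we move to $\Re s=-\frac18$. The zeros of $\mathcal G$ cancel the poles
of $\mathcal Z_q(\alpha+s,\beta+s)$. So, for each $t$, we obtain
$\varphi^*(q)\mathcal Z_q(\alpha,\beta)+O(qT^{-1/9})$.

The off-diagonal part is
\[
\sum_{i,j}z_iz_j'\sum_{l\ne0}\prod_p\mathfrak S_p(l)\int(y+l)^{-\alpha_i}y^{-\beta_j}\mathcal K(y+l,y)\,dy,
\]
where $\mathfrak S_p(l)=\int f_{i,p}(y+l)f'_{j,p}(y)dy$ for $p\nmid q$. For
$p^k\|q$ the integral is restricted to units $y$ and $y+l$, and is multiplied by
$\varphi(p^k)\mathbf 1_{p^k|l}-\varphi(p^{k-1})\mathbf 1_{p^{k-1}|l}$. Put
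$\gamma=\alpha_i+\beta_j$ and $v=\gamma+2s$. On $\Re s=\frac14$ the integrals over
$y$ are beta integrals, and $l$ and $-l$ together give
\[
|l|^{-v}\,\Gamma(v)\bigg(\frac{\Gamma(\frac12-\beta_j-s+it)}{\Gamma(\frac12+\alpha_i+s+it)}
+\frac{\Gamma(\frac12-\alpha_i-s-it)}{\Gamma(\frac12+\beta_j+s-it)}\bigg).
\]
The bracket vanishes at $v=1$, and is $2t^{-\gamma}\cos(\pi\gamma/2)+O(1/T)$ at
$s=0$. We move to $\Re s=1$ and sum over all $l$. This produces $\prod_pS_p(v)$,
where $S_p(v)=\sum_{k\ge0}\mathfrak S_p(p^k)p^{-kv}$. Since
\[
\int f_{i,p}(y)e(\{y/p\}_p)\,dy=\sum_{i'\ne i}p^{-1+\alpha_i-\alpha_{i'}}+O(p^{\varepsilon-2}),
\]
the product equals $\zeta(v)\prod_{i'\ne i,\,j'\ne j}\zeta(1+2s+\alpha_{i'}+\beta_{j'})$
times a function that is holomorphic for $\Re s\ge-\frac18$, and is
$O(q^{5/4+\varepsilon})$ on $\Re s=-\frac18$. We move to this line, crossing only
the pole at $s=0$, with error $O(qT^{-1/9})$ for each $t$.

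We claim that the residue is, to within the same error, $\varphi^*(q)$ times the
term $I=\{i\}$, $J=\{j\}$ of \eqref{recipe}, with $x=\log(qt/2\pi)$. In view of
the functional equation of $\zeta(\gamma)$ it suffices to show that
\begin{equation}\label{local}
\frac{1-p^{-\gamma}}{1-p^{\gamma-1}}\,z_{i,p}z'_{j,p}S_p(\gamma)
\end{equation}
equals $\varphi^*(p^k)p^{-k\gamma}$ if $p^k\|q$ with $k\ge1$, and the Euler factor
of $\mathcal Z_q(\alpha',\beta')$ if $p\nmid q$. The first case is a geometric
series, as the admissible $y$ have measure $1-1/p$ if $p|l$ and $1-2/p$ if not. In
the second case
\[
S_p(\gamma)=(1-1/p)^{-1}\iint f_{i,p}(x)f'_{j,p}(y)|x-y|_p^{\gamma-1}dx\,dy.
\]
Sorting by valuations, we see that \eqref{local} is
$\sum_{k,k'}\sigma_\alpha(p^k)\sigma_\beta(p^{k'})p^{-(k+k')/2}\lambda_{k'-k}$,
where, for $n\ge1$,
\[
\lambda_n=\lambda p^{n(\beta_j-1/2)},\quad\lambda_{-n}=\lambda p^{n(\alpha_i-1/2)},\quad
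\lambda_0=\lambda+p^{-\gamma},\quad\lambda=\frac{(1-1/p)(1-p^{-\gamma})}{1-p^{\gamma-1}}.
\]
By partial fractions the $\lambda_n$ are the Laurent coefficients on $|u|=1$ of
\[
\frac{(1-up^{-1/2-\alpha_i})(1-u^{-1}p^{-1/2-\beta_j})}{(1-up^{-1/2+\beta_j})(1-u^{-1}p^{-1/2+\alpha_i})},
\]
and the claim follows.

Thus $\mathcal D^\circ$ supplies the ten terms of \eqref{recipe} with $|I|\le1$.
As the shifts sum to zero, $\mathcal D_{-\beta,-\alpha}$ supplies the other ten.
The total error in this evaluation is $O(Q^2T^{8/9})$.

\section{The error term}

We write $Q$ for $Q'$ in \eqref{Sigma}. The shifts are now arbitrary, subject to
the conventions of Section 2.

\begin{prop}
Assume $(\mathrm H_\kappa)$. Let $1\ll Q\ll T$ and $QT\prec X\prec(QT)^{3/2}$, and
let $E\ge1$ be at most a sufficiently small power of $T$. Then
$\Sigma-\Sigma^\circ\prec X(\mathcal E+\sqrt{Q\mathcal E})$, where
\[
\mathcal E=E^{O(1)}\big(T^{2/3}+Q^{3/4}T^{1/6}\big)+(QT/E)^\kappa\big(Q/E+T^{2/3}\big).
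\]
\end{prop}

For smaller $X$ both $\Sigma$ and $\Sigma^\circ$ are negligible. Put $H=X/T=QR$.
After separating variables we have
$\Sigma=\int_0^1\omega(\theta)S_1(\theta)\overline{S_2(\theta)}d\theta$. Here
$S_1(\theta)=\sum_n\sigma_\alpha(n/h)W_1(n/X)e(n\theta)$, the sum $S_2$ is formed
likewise from $\overline\beta$ and $h'$, and
\[
\omega(\theta)=\sum_d\sum_{r\ne0}\phi(d,r)e(-fdr\theta),\qquad
\phi(d,r)=W_3\Big(\frac{fd}Q\Big)\int W_4(x)e\Big(\frac{xr}R\Big)dx.
\]
Poisson summation in $r$ gives
$\omega(\theta)\prec Q+R\,\#\{(d,p):d\asymp Q,\ |\theta-p/d|\asymp1/H\}$. At most
$O(1+Q_0^2/H)$ of these fractions, in lowest terms, have denominator of size
$Q_0$. Therefore
\begin{equation}\label{sup}
\omega(\theta)\prec Q+ER+\omega^+(\theta),\qquad
\omega^+(\theta)=\sum_{d\le Q/E}\frac Hd\,\#\{p:|\theta-p/d|\asymp1/H\}.
\end{equation}
If $\xi\prec1/X$ then $|a/c+\xi-p/d|\asymp1/H$ forces $0<|ad-pc|\ll cd/H$. Hence
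\begin{equation}\label{mean}
\sum_{a\md c}|\omega(a/c+\xi)|\prec cQ,\qquad\sum_{a\md c}\omega^+(a/c+\xi)\prec cQ/E.
\end{equation}

We apply Lemma 6 with
\[
C=X^{1/2}T^{-1/6},
\]
and split $S_i=S_i^\sharp+S_i^\flat$ at each point $a/c+\xi$. The product
$S_1^\sharp\overline{S_2^\sharp}$ yields $\Sigma^\circ$. The error comes from
$c>CT^{-\varepsilon}$, and is $\prec XH/C\prec XT^{2/3}$.

We divide what remains smoothly into blocks $c\asymp C_1$, $\pm\xi\asymp J/X$,
with $C_1J\prec X/C$, treating the range $|\xi|\ll T^{1/6}/X$ as a single block.
Call a block \emph{small} if $C_1^2J\ll XT^{-1/6}$. By Lemma 4 the integral of
$|S_i^\flat|^2$ over the arcs of a small block is
$\prec XT^{-1/6}+X^2/C^3=X(T^{-1/6}+H^{-1/2})$. The terms $Q+ER$ in \eqref{sup}
therefore contribute $\prec EX(Q^{1/2}T^{1/3}+T^{1/2})\prec X\mathcal E$.

For $\omega^+$ we use $|S^\flat|^2\le2|S|^2+2|S^\sharp|^2$. The arcs overlap
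$\prec1$ times, so Lemma 4 and \eqref{mean} give the bound
\[
\max_{Q_0\le Q/E}\frac H{Q_0}\mathcal B(Q_0,T)+\frac{XQ}E\prec X\mathcal E.
\]
Thus $|\omega||S_i^\flat|^2$ has integral $\prec X\mathcal E$ over the small
blocks. These contain the effective support of $S_i^\sharp$. By \eqref{mean} and
Cauchy's inequality the cross terms are then $\prec X\sqrt{Q\mathcal E}$.

We now fix a block that is not small. Here $S_i^\flat=S_i$, and
\begin{equation}\label{block}
CT^{-1/6}\prec C_1\ll C,\qquad T^{1/6}\ll J\prec T^{1/2},\qquad C_1J\prec X/C.
\end{equation}
Since $\xi H\prec T^{-1/2}$, Taylor expansion replaces $\omega(a/c+\xi)$ by
functions of the same shape evaluated at $a/c$. We fix $f_1=(f,c)$, $h_1=(h,c)$
and $h_1'=(h',c)$, write $f=f_1f_2$, $h=h_1h_2$, $h'=h_1'h_2'$, and put
$a=\overline{f_2b}$. As in \eqref{kernel}, a change of variable turns
$e(\xi(n_1-n_2))$ into $(n_2/n_1)^{it}$ with $|t|\asymp J$. We separate variables
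and apply Lemma 2 to both sums. The product of the two gamma factors is inert in
$t/J$, and the common sign $\pm$ is absorbed by reflecting $W_4$. The block is
thus reduced to
\begin{equation}\label{dual}
\int\varpi^{it}\sum_c\Upsilon\Big(\frac c{C_1},\frac tJ\Big)\ssum_{b\md c}
\omega\Big(\frac{\overline{f_2b}}c\Big)\mathcal F_1(c,b)\overline{\mathcal F_2(c,b)}\,dt.
\end{equation}
Here $\Upsilon$ is inert, $\varpi=h_1^3h'/(h_1'^3h)$,
\[
\mathcal F_1(c,b)=\tP_N(-t;c/h_1,\overline{h_2}f_2b),\qquad N\approx(C_1J)^3/X,
\]
and $\mathcal F_2$ is similar. These functions make sense for every $c$ with the
prescribed values of $f_1,h_1,h_1'$, and for every $b$.

For $\ell\ge1$ put
\[
\omega_\ell(c,b)=\frac{f_1}{c\ell}\sum_{|k_1k_2|>T^{1/12}}
\widehat\phi\Big(\frac{f_1k_1}{c\ell},\frac{f_1k_2}{c\ell}\Big)e\Big(\frac{f_1k_1k_2\ell b}c\Big).
\]
Poisson summation in $d$ and $r$ shows that
$\omega(\overline{f_2b}/c)-\omega_1(c,b)\prec1+T^{1/12}H/C_1$. Indeed the terms
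$k_2=0$ vanish, while the terms $k_1=0$ cancel the missing terms $r=0$ up to an
error $\prec1+H/c$. Since $T^{1/12}H/C_1\prec Q^{3/4}T^{1/6}$, \eqref{mass} allows
us to replace $\omega$ by $\omega_1$ in \eqref{dual}.

Next we enlarge the sum, so that it will run over a full lattice. We replace
$\Upsilon(c/C_1,t/J)\,\omega_1$ by
$\sum_\ell\Upsilon(c\ell/C_1,t/J)\,\omega_\ell$, and sum over all $b$, with the
weight
\begin{equation}\label{weight}
\sum_{\substack{m_0|(b,c),\ m_0\le E\\(\ell,m_0hh'f)=1}}\mu(m_0)\sum_{\ell_0|\ell,\ \ell_0\le E}\mu(\ell_0).
\end{equation}
This weight is $\prec1$. It equals $1$ if $\ell=(b,c)=1$, and vanishes if
$1<\ell\cdot(b,c)\le E$.

We must bound the terms that have been added. Let $\ell\asymp L$ and
$(b,c/h_1)=m$, so that $E\prec Lm$. Poisson summation in $k_1$ gives
\[
\omega_\ell(c,b)\prec Q+Q^{3/4}T^{1/6}+R\,\#\Big\{(q,k_2):q\approx\frac QL,\ |k_2|\approx\frac{C_1}R,\
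q\equiv b\ell k_2\md{c/f_1}\Big\}.
\]
Here $C'\approx C_1/L$ and $X'\approx X/L^3$. By \eqref{mass} the first two terms
contribute $\prec X(Q+Q^{3/4}T^{1/6})/E$ in all. To the last we apply Lemma 5,
after multiplying the congruence by $f$. We have $S_1\approx LC_1/R$,
$T_1\approx T$ and $C'^2J/X'\prec L$, so the contribution is
\[
\prec RL\,\mathcal B\Big(\frac Q{Lm},T\Big)\prec X\Big(\frac{QT}E\Big)^\kappa\Big(\frac Q{Lm^2}+\frac{T^{2/3}}m\Big).
\]
The sum over $m$ and dyadic $L$ is $\prec X\mathcal E$.

It remains to treat the enlarged sum. From here on $\prec$ may conceal powers of
$E$ as well. Fix $m_0$ and $\ell_0$ in \eqref{weight}, and put
$M=(m_0hh'f)^{10}$, $\ell=\ell_0\ell_1$ and $k=\ell_0f_1k_1k_2$. We restrict to
$|k|\asymp K$, where $T^{1/12}\ll K\prec C_1^2/H$. Let
\[
n_j=\begin{pmatrix}1&j/m_0\\0&1\end{pmatrix},\qquad
\lambda_j=n_j\begin{pmatrix}1/h_1&0\\0&h_2/(f_2h_1)\end{pmatrix},
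\]
and let $\iota(c,d)$ indicate that $m_0|c$, that $c$ gives the prescribed
$f_1,h_1,h_1'$, and that $f_2h_1|d$. Direct substitution shows that, for such $c$,
\[
\mathbf 1_{m_0|b}\,\mathcal F_1(c,b)=\frac1{\sqrt c}\sum_{d\md c}e\Big(\frac{bd}c\Big)F_1(c,d),
\]
where
\[
F_1(v)=\frac{\sqrt{h_1}}{m_0}\sum_{j\md{f_2m_0}}\iota(vn_j)\,\Pi_N^*(-t;v\lambda_j).
\]
We define $F_2$ similarly. On summing over $b$, each pair $k_1,k_2$ gives
\begin{equation}\label{shift}
\frac H{C_1}\int\varpi^{it}\sum_{(\ell_1,M)=1}\sum_c\Upsilon\Big(\frac{c\ell}{C_1},\frac tJ\Big)
\sum_{d\md c}F_1(c,d)\overline{F_2(c,d+k\ell_1)}\,dt,
\end{equation}
with a new inert function $\Upsilon$.

Define $F_1(v,g)$ by writing $\Pi_N^*(-t;v\lambda_j,\lambda_j^{-1}g)$ in the
formula for $F_1$. Then $F_1(v\gamma,g)=F_1(v,\gamma g)$ for
$\gamma\in\Gamma_0(M)$. Indeed, if $\gamma$ has first row $(a,b)$ and
$j'=a(aj+bm_0)$, then $n_{j'}^{-1}\gamma n_j$ lies in $\Gamma$ and is diagonal
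modulo $M/m_0^2$. It therefore preserves $\iota$, and
$\lambda_{j'}^{-1}\gamma\lambda_j\in\Gamma$.

The pairs $v=(c,d)$, $u=(0,\ell_1)$ in \eqref{shift} represent, once each, the
$\Gamma_0(M)$-orbits of pairs of integer vectors with $\det(v,u)>0$, $M|u_1$ and
$(u_2,M)=1$. Choose
\[
V^2\approx C_1K+\sqrt{NC_1K},\qquad U=C_1/(\ell_0V),
\]
with a sufficiently large implied factor in $V$. As $N/C_1\prec J^2$, we have
\begin{equation}\label{z}
N/V^2\le Z_0:=V/(KU)\prec JT^{-1/24}.
\end{equation}
Take fixed bump functions $\psi,\upsilon\ge0$ on $\R^2$, with $\psi$ supported
near $(0,1)$. The integral $\int_G\psi(vg/V)\upsilon(ug/U)dg$ is a smooth function
of $\det(v,u)/UV=c\ell/C_1$, and we can arrange that it is positive on the support
of $\Upsilon$. We insert this integral in \eqref{shift}, dividing $\Upsilon$ by
it.

Now we replace $F_1(v)$ and $F_2(v+ku)$ by $F_1(v,g)$ and $F_2(v+ku,g)$. Write
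$y=vg$ and $y'=ug$, and let $\nu_1,\nu_2$ be the values of $\nu/\det\lambda_j$ in
the two sums. By \eqref{base} the replacement is compensated by the factor
\begin{equation}\label{phase}
e\bigg(\frac{y_2'}{\det(y,y')}\Big(\frac{\nu_1}{y_2}-\frac{\nu_2}{y_2+ky_2'}\Big)\bigg).
\end{equation}
The oscillation in $t$ is exactly $(\nu_1/\nu_2)^{it}$, so we may assume that
$\log(\nu_1/\nu_2)\prec1/J$. By \eqref{z} we may therefore insert a smooth cut-off
in $Z_0\log(\nu_1/\nu_2)$. Since $ky_2'/y_2\ll1/Z_0$ and $N/V^2\le Z_0$, the
factor \eqref{phase} is then inert as a function of $y/V$, $y'/U$, $\nu_1/N$ and
$Z_0\log(\nu_1/\nu_2)$. We also insert a redundant cut-off in $(y+ky')/V$, and
separate variables. This moves $t$ by $\prec Z_0$, so that we still have
$|t|\asymp J$.

The summand is now invariant under $\Gamma_0(M)$, and we can fold the integral
over $G$. Denote by $\mathsf F_i(v,g)$ the product of $F_i(v,g)$ with its cut-off.
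These functions do not depend on $k$. For each $t$ we obtain
\[
\int_{\Gamma_0(M)\backslash G}\sum_v\sum_u\upsilon_k(ug/U)\,\mathsf F_1(v,g)\overline{\mathsf F_2(v+ku,g)}\,dg,
\]
where $\upsilon_k$ is inert and $u$ runs over a union of classes modulo $M$. We
apply Parseval's identity in $v$ and Poisson summation in $u$. The expression is
\begin{equation}\label{pos}
\prec U^2\iint\big(|\widehat{\mathsf F}_1(\theta,g)|^2+|\widehat{\mathsf F}_2(\theta,g)|^2\big)\,
\#\{z\in M^{-1}\Z^2:|g^{-1}(k\theta-z)|\prec1/U\}\,d\theta\,dg.
\end{equation}
This is non-negative, so we may sum over all $|k|\asymp K$, each $k$ arising from
$\prec1$ pairs $k_1,k_2$.

To compare \eqref{pos} with Lemma 7 we pass to $\Gamma(M)\backslash G$ and treat
each $j$ separately. In terms of $v\lambda_j\in\Z^2$ the conditions on $v$ are
periodic modulo $M$. Hence the $j$-th part of $\widehat{\mathsf F}_1(\theta,g)$ is
a combination of $\prec1$ values $\widehat F(\theta_1,g_1)$, where
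\[
\theta_1\in\lambda_j^{-1}\theta+M^{-1}\Z^2,\qquad g_1=(\det\lambda_j)^{1/2}\lambda_j^{-1}g.
\]
A pair $(k,z)$ counted in \eqref{pos} gives
$|g_1^{-1}(M^2k\theta_1-z_1)|\prec1/U$ for some $z_1\in\Z^2$. Moreover
$(\theta_1,g_1)$ covers its domain $\prec1$ times. The block is therefore
$\prec(H/C_1)\mathcal N$, where $K$, $U$ and $V$ are altered by factors $\approx1$.
The hypotheses of Lemma 7 hold by \eqref{z} and the choice of $V$.

Finally, \eqref{block} and $X\prec(QT)^{3/2}\prec T^3$ give
\begin{gather*}
NC_1\prec XT^{1/3},\qquad N\prec T^2,\qquad N/J\prec X/C\prec T^{5/3},\qquad C_1\prec T^{4/3},\\
\Lambda\approx X/C_1^2\prec T^{2/3},\qquad JK\le K\Lambda\prec T,\qquad
C_1\Lambda\prec X^{1/2}T^{1/3}\prec Q^{3/4}T^{13/12},\\
V^2/C_1\prec K+\sqrt{NC_1/H}\prec T^{2/3},\qquad NU^2/C_1\prec\sqrt{NC_1}\prec T^{5/3}.
\end{gather*}
Lemma 7 now shows that $(H/C_1)\mathcal N\prec X(T^{2/3}+Q^{3/4}T^{1/12})$. This
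proves the Proposition.

\section{Deduction of Theorems 1 and 2}

We begin with Theorem 2. By \eqref{ls} the hypothesis $(\mathrm H_1)$ holds.
Assume $(\mathrm H_\kappa)$, and consider the part of $\mathcal M$ with
$q\asymp Q$ and $|t|\asymp T$. In view of \eqref{ls} we may suppose that $Q\le T$.
The approximate functional equation replaces $L(\frac12+it,\chi)^3$ by sums
$\sum_nd_3(n)\chi(n)n^{-1/2-it}W(n/X)$ with $X\prec(QT)^{3/2}$. Using Gauss sums,
we bound their mean square by
\[
\sum_q\Psi\Big(\frac qQ\Big)\sum_{p\md q}\int w\Big(\frac tT\Big)
\Big|\sum_n\frac{d_3(n)e(np/q)}{n^{1/2+it}}W\Big(\frac nX\Big)\Big|^2dt,
\]
where $\Psi$ and $w$ are fixed smooth majorants. The diagonal is $\prec Q^2T$. By
\eqref{kernel} the rest is $QT\,\Sigma/X$, with $D=1$ and $\alpha=\beta=0$. The
bound $\varrho_i\ll(cT)^\varepsilon/c$ persists at zero shifts by the maximum
principle, so \eqref{pred} gives $\Sigma^\circ\prec XQ$. The Proposition then
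bounds the mean square by
\[
QT(Q+\mathcal E)\prec\big(E^{O(1)}+(QT/E)^\kappa\big)(Q^2T+QT^{5/3}).
\]
We take $E=(QT)^{\eta\kappa}$, with $\eta$ a small absolute constant. Thus
$(\mathrm H_\kappa)$ implies $(\mathrm H_{\kappa'})$ for
$\kappa'=\kappa-\eta\kappa^2/2$, and Theorem 2 follows by iteration.

Now suppose that $T^{2/3+\varepsilon_0}\le Q\le T$. Since $\kappa$ may be taken
arbitrarily small, we have
$\mathcal E\prec Q(E^{O(1)}T^{-\varepsilon_0/4}+E^{-1})$. We choose $E$ to be a
small power of $T$, and $D_0$ a much smaller power. By \eqref{reduce} and the
evaluation of $\mathcal D^\circ$,
\[
\mathcal I=\sum_q\Psi\Big(\frac qQ\Big)\varphi^*(q)\int w\Big(\frac tT\Big)
P_q\Big(\log\frac{qt}{2\pi};\alpha,\beta\Big)dt+O\Big(\frac{Q^2T^{1+\varepsilon}}{D_0}\Big),
\]
uniformly on the circle $|z|=1/\log T$. Both sides are holomorphic in $z$, so the
formula holds at $z=0$. There the integrand is non-negative. We may therefore take
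for $\Psi$ and $w$ majorants and minorants of the characteristic function of
$[1,2]$, agreeing with it except within $1/D_0$ of the end points. We apply the
result, with $\varepsilon_0$ halved, to the dyadic ranges in $Q/D_0<q\le Q$. The
smaller moduli are covered by Theorem 2, and Theorem 1 follows.

\begin{thebibliography}{99}
\bibitem{BH} H. M. Bui and D. R. Heath-Brown, A note on the fourth moment of
Dirichlet $L$-functions, \emph{Acta Arith.} 141 (2010).
\bibitem{CL} V. Chandee and X. Li, The sixth moment of automorphic $L$-functions,
\emph{Algebra Number Theory} 11 (2017).
\bibitem{CLMR} V. Chandee, X. Li, K. Matom\"aki and M. Radziwi\l\l, The sixth
moment of Dirichlet $L$-functions at the central point, preprint (2024).
\bibitem{CFKRS} J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein and
N. C. Snaith, Integral moments of $L$-functions, \emph{Proc. London Math. Soc.}
91 (2005).
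\bibitem{CG} J. B. Conrey and S. M. Gonek, High moments of the Riemann
zeta-function, \emph{Duke Math. J.} 107 (2001).
\bibitem{CIS} J. B. Conrey, H. Iwaniec and K. Soundararajan, The sixth power
moment of Dirichlet $L$-functions, \emph{Geom. Funct. Anal.} 22 (2012).
\bibitem{DFI} W. Duke, J. Friedlander and H. Iwaniec, Bounds for automorphic
$L$-functions, \emph{Invent. Math.} 112 (1993).
\bibitem{FP} A. de Faveri and M. Pandey, The sixth moment of the Riemann zeta
function, arXiv:2610.01035.
\bibitem{G} P. X. Gallagher, A large sieve density estimate near $\sigma=1$,
\emph{Invent. Math.} 11 (1970).
\bibitem{HB1} D. R. Heath-Brown, The fourth power mean of Dirichlet's
$L$-functions, \emph{Analysis} 1 (1981).
\bibitem{HB2} D. R. Heath-Brown, A new form of the circle method, and its
application to quadratic forms, \emph{J. reine angew. Math.} 481 (1996).
\bibitem{HY} C. P. Hughes and M. P. Young, The twisted fourth moment of the
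Riemann zeta function, \emph{J. reine angew. Math.} 641 (2010).
\bibitem{Hu} M. N. Huxley, The large sieve inequality for algebraic number fields
II, \emph{Proc. London Math. Soc.} 21 (1970).
\bibitem{IL} H. Iwaniec and X. Li, The orthogonality of Hecke eigenvalues,
\emph{Compos. Math.} 143 (2007).
\bibitem{KZ} E. M. K\i ral and F. Zhou, The Voronoi formula and double Dirichlet
series, \emph{Algebra Number Theory} 10 (2016).
\bibitem{Li} X. Li, The Voronoi formula for the triple divisor function, in
\emph{Automorphic forms and $L$-functions}, Adv. Lect. Math. 30 (2014).
\bibitem{Liu} B. Liu, On a complete written proof of the Generalized Riemann
Hypothesis for Dirichlet $L$-functions, arXiv:2611.38136.
\bibitem{MS} S. D. Miller and W. Schmid, Automorphic distributions,
$L$-functions, and Voronoi summation for $GL(3)$, \emph{Ann. of Math.} 164 (2006).
\bibitem{Mu} R. Munshi, The circle method and bounds for $L$-functions III,
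\emph{J. Amer. Math. Soc.} 28 (2015).
\bibitem{S} K. Soundararajan, The fourth moment of Dirichlet $L$-functions, in
\emph{Analytic number theory}, Clay Math. Proc. 7 (2007).
\bibitem{W} X. Wu, The fourth moment of Dirichlet $L$-functions along the
critical line, \emph{Forum Math.} 35 (2023).
\bibitem{Y} M. P. Young, The fourth moment of Dirichlet $L$-functions,
\emph{Ann. of Math.} 173 (2011).
\end{thebibliography}
\end{document}
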